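\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Vc}{\mathcal V}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Local cohomology of powers]{Powers of ideals and the growth of their local cohomology}
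\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(R,\mm)$ be a reduced equidimensional local ring of dimension $d$, essentially of finite type over a field of characteristic zero, and let $I$ be an ideal. We prove that the length of $H^i_\mm(I^n)$, divided by $n^d$, has a finite limit if the modules $H^j_\mm(I^n)$ with $j\le i$ have finite length for large $n$. For homogeneous ideals we obtain a limiting density for the graded components, without any finiteness assumption. Our argument uses the Frobenius maps of all large primes. It also shows that $h^i(X,L^n)/n^{\dim X}$ converges for every line bundle on a projective variety in characteristic zero, which answers a question of K\"uronya. All three statements fail in every positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Let $(R,\mm)$ be a noetherian local ring, or a standard graded algebra over a field, of dimension $d$. Let $I$ be a proper ideal of $R$, homogeneous in the graded case, and write $\lambda$ for length. Three basic theorems describe the large powers of $I$. If $I$ is $\mm$-primary, then $\lambda(R/I^n)$ is eventually a polynomial of degree $d$. The depth of $R/I^n$ is eventually constant, by Brodmann \cite{Br}. In the graded case, its regularity is eventually linear, by Cutkosky--Herzog--Trung, Kodiyalam and Trung--Wang \cite{CHT,K,TW}. Nguyen and Vu \cite{NV} computed the last two invariants for all powers of a sum of ideals in disjoint sets of variables, in characteristic zero and for monomial ideals.

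All these results concern the modules $H^i_\mm(R/I^n)$. Depth and regularity record where they vanish, while the Hilbert--Samuel function measures the size of one of them. In this paper we study the size of the others. The question is whether they have a multiplicity, that is, whether
\[
\lambda\big(H^i_\mm(R/I^n)\big)/n^d
\]
converges when the lengths are finite.

For $i=0$ the answer is positive. This is due to Cutkosky, H\`a, Srinivasan and Theodorescu \cite{CHST} for homogeneous ideals of polynomial rings in characteristic zero, and to Cutkosky \cite{Cu} for analytically unramified local rings. The limit can be irrational \cite{CHST}. These proofs rest on the multiplicative structure of $H^0$, which is not available in higher cohomological degree. The case $i>0$ was taken up by Dao and Monta\~no \cite{DM1,DM2}. For homogeneous ideals of polynomial rings, they bounded the part of $H^i_\mm(R/I^n)$ of degree at least $-\alpha n$ by a multiple of $n^d$. They deduced that the upper limit is finite in many cases, and proved that the limit exists for certain monomial ideals. As far as we know, existence has remained open even for ideals of smooth complex projective varieties.

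Our method replaces multiplication of sections by the Frobenius map. After reduction modulo a prime $p$, the cohomology of $I^{pn}$ is at most $p^d$ times as large as that of $I^n$, up to an error that we bound uniformly in $p$. Semicontinuity carries this inequality back to characteristic zero. There it holds for all large primes, and the primes are dense enough to force convergence.

\begin{thm}\label{thm_main}
Let $(R,\mm)$ be a reduced equidimensional local ring of dimension $d$, essentially of finite type over a field of characteristic zero. Let $I$ be a proper ideal and $i\ge0$. Assume that:
\begin{enumerate}[\quad\rm(i)]
\item $H^j_\mm(R)$ has finite length for $j\le i+1$, e.g.\ $R$ is Cohen--Macaulay and $i\le d-2$;
\item $H^j_\mm(R/I^n)$ has finite length for $j\le i$ and $n\gg0$.
\end{enumerate}
Then the limit
\[
\gamma_i(I)=\lim_{n\to\infty}\frac{\lambda\big(H^i_\mm(R/I^n)\big)}{n^d}
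\]
exists and is finite. Moreover, there is a constant $C$ such that for all $n\gg0$,
\[
\lambda\big(H^i_\mm(R/I^n)\big)\ge\gamma_i(I)n^d-Cn^{d-1}.
\]
\end{thm}

If $R$ is regular and $R/I$ is equidimensional and locally a complete intersection on the punctured spectrum, the theorem applies to every $i<\dim R/I$ (Corollary \ref{cor_lci}). If $i=1$, or if $i$ is the eventual depth of $R/I^n$, then (ii) asks only that the lengths in question be finite. In the graded case no finiteness is needed, provided that we work degree by degree.

\begin{thm}\label{thm_density}
Let $R$ be a reduced standard graded algebra of dimension $d$ over a field $k$ of characteristic zero. Let $I$ be any proper homogeneous ideal and $1\le i\le d-2$. There is a continuous function $\phi_i\colon\mathbb R\to\mathbb R$ such that
\[
\lim_{n\to\infty}\frac{\dim_kH^i_\mm(R/I^n)_{\lfloor\tau n\rfloor}}{n^{d-1}}=\phi_i(\tau),
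\]
uniformly for $\tau$ in bounded intervals. Furthermore, for every real number $\alpha$,
\[
\lim_{n\to\infty}\frac{\lambda\big(H^i_\mm(R/I^n)_{\ge-\alpha n}\big)}{n^d}=\int_{-\alpha}^\infty\phi_i(\tau)\,d\tau<\infty.
\]
\end{thm}

Behind Theorem \ref{thm_density} is a problem in algebraic geometry. For a line bundle $L$ on a projective variety $X$, K\"uronya \cite{Ku} defined the asymptotic cohomological function $\widehat h^i(X,L)$ as an upper limit of normalized values of $h^i(X,L^n)$; see also \cite{dFKL,De}. He left open whether it is a limit. This is known for $i=0$, where $\widehat h^0$ is the volume \cite[Example 11.4.7]{La}, and on special varieties such as surfaces, abelian varieties and toric varieties. We prove it in general.

\begin{thm}\label{thm_bundles}
Let $X$ be a reduced projective scheme of dimension $d\ge1$ over a field of characteristic zero, and let $L$ be a line bundle on $X$. For every $i$, the limit $\gamma=\lim_{n\to\infty}h^i(X,L^n)/n^d$ exists. Moreover, $h^i(X,L^n)\ge\gamma n^d-Cn^{d-1}$ for a constant $C$ and all $n\ge1$.
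\end{thm}

Although the proofs take place in positive characteristic, the three theorems are false in every positive characteristic (Example \ref{ex_charp}).

Two earlier ideas are essential to us. Arapura \cite{Ar} and Totaro \cite{To} use Frobenius and reduction modulo large primes to deduce the vanishing of cohomology for high powers from its vanishing for one power. We apply that strategy to the size of cohomology. The required comparison of $R^{1/p}$ with a free module, with a uniform error term, comes from Hilbert--Kunz theory and tight closure \cite{Mo,HH,Tu}.

Section \ref{sect_background} collects the facts we need about reduction modulo $p$. Section \ref{sect_bounds} gives a bound for the length of local cohomology that is uniform in families; it controls all our error terms. In Section \ref{sect_powers} we prove Theorem \ref{thm_main} and give applications, among them one to mixed sums. Theorems \ref{thm_bundles} and \ref{thm_density} are proved in Section \ref{sect_bundles}, and Section \ref{sect_charp} contains the counterexample.

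\section{Background}\label{sect_background}

\subsection{Models and fibers}\label{subsect_models}
Let $A$ be a noetherian domain with fraction field $K$. For $s\in\Spec A$ with residue field $\kappa(s)$, put
\[
S=K[x_1,\dots,x_r]_{(x)},\qquad S_s=\kappa(s)[x_1,\dots,x_r]_{(x)}.
\]
We write $\mm$ for the maximal ideal of each of these rings. A finitely generated module over $S[y_0,\dots,y_\ell]$, or a coherent sheaf on $\PP^\ell_S$, has a model over $A[x]_u$ for some $u\in A[x]$ with $u(0)\ne0$. Base change of the model to $S_s$ gives the \emph{fiber} at $s$, denoted by a subscript $s$. Taking $r=0$ gives the usual fibers of affine $K$-algebras and projective $K$-schemes.

A statement holds for \emph{general} $s$ if it holds on a dense open subset of $\Spec A$. This includes the generic point, where the fiber is the original object. When a statement involves a varying exponent, the open set is understood to be independent of that exponent. By generic freeness, finitely many exact sequences remain exact on general fibers. In particular, nonzerodivisors remain nonzerodivisors, and the cohomology of a bounded complex commutes with taking general fibers.

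If $K$ is finitely generated over $\mathbb Q$, we take $A$ finitely generated over $\Z$. Then closed points of $\Spec A$ have finite residue fields. Every dense open subset contains closed points of residue characteristic $p$ for all large primes $p$.

\subsection{Frobenius}
The next lemma is the discriminant argument of Hochster and Huneke \cite[Section 6]{HH}. What matters is that $c$ does not depend on $p$.

\begin{lem}\label{lem_disc}
Assume that $K$ has characteristic zero. Let $B$ be a reduced equidimensional affine $K$-algebra and $Q\subseteq B$ a Noether normalization. There is $0\ne c\in Q$ such that the following hold for general $s$, if $\kappa(s)$ is finite of characteristic $p$:
\begin{enumerate}[\quad\rm(i)]
\item $B_s$ is reduced and $c$ is a nonzerodivisor on it;
\item the map $B_s\otimes_{Q_s}Q_s^{1/p}\to B_s^{1/p}$ is injective, and its image contains $cB_s^{1/p}$.
\end{enumerate}
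If $B$ and $Q$ are graded, then $c$ can be chosen homogeneous.
\end{lem}
\begin{proof}
The $Q$-module $B$ is torsion-free, so it embeds in a free module. Choose $b_1,\dots,b_\nu\in B$, homogeneous in the graded case, forming a basis of $B\otimes_Q\Frac Q$. Put $c=\det(\Tr(b_jb_l))$. It lies in $Q$, and it is nonzero by separability.

For general $s$, the module $B_s$ is torsion-free over $Q_s$, and the $b_j$ form a basis of $E=B_s\otimes_{Q_s}F$, where $F=\Frac Q_s$. Their discriminant is the image of $c$, which is nonzero. Hence $E$ is \'etale over $F$. This gives (i), and also $E\otimes_FF^{1/p}=E^{1/p}$. The map in (ii) is therefore injective, because its source is torsion-free.

Write an element $w\in B_s^{1/p}$ as $\sum w_jb_j$ with $w_j\in F^{1/p}$. The traces of the $wb_l$ over $F^{1/p}$ are integral over the normal ring $Q_s^{1/p}$, so they belong to it. By Cramer's rule, $cw_j\in Q_s^{1/p}$ for all $j$.
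\end{proof}

\subsection{Elementary lemmas}
We need the usual polynomial estimates for cohomology (compare \cite{La,Ku}) with constants valid on general fibers. Given line bundles $L_1,\dots,L_t$ and $\ba\in\Z^t$, write $L^\ba=\bigotimes L_j^{a_j}$ and $|\ba|=\sum|a_j|$.

\begin{lem}\label{lem_poly}
Let $Z$ be a projective $K$-scheme with line bundles $L_1,\dots,L_t$.
\begin{enumerate}[\quad\rm(i)]
\item Let $\Fc$ be a coherent sheaf whose support has dimension at most $\delta$. There is $C$ such that for general $s$ and all $i,\ba$,
\[
h^i(Z_s,\Fc_s\otimes L^\ba)\le C(1+|\ba|)^\delta.
\]
\item Assume that $\dim Z\le\delta$, where $\delta\ge1$. There is $C$ such that for general $s$ and all $i,\ba,\bb$,
\[
|h^i(Z_s,L^\ba)-h^i(Z_s,L^\bb)|\le C\,|\ba-\bb|\,(1+|\ba|+|\bb|)^{\delta-1}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is clear for $\delta=0$. Assume that it holds for $\delta-1$.

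For (ii), write $L_j=\Oc_Z(D-D')$ with $D,D'$ effective Cartier divisors. The sheaf $L^\ba(-D')$ embeds in $L^\ba$ and in $L^\ba\otimes L_j$, with cokernels $L^\ba|_{D'}$ and $(L^\ba\otimes L_j)|_D$. The same is true on general fibers. Hence changing one entry of $\ba$ by $1$ changes $h^i$ by at most $C(1+|\ba|)^{\delta-1}$. Summing along a shortest path from $\ba$ to $\bb$ gives (ii).

For (i), filter $\Fc$ with quotients $\Oc_W(e)$, where $W$ is integral of dimension at most $\delta$. Add $\Oc(1)$ to the list of line bundles and apply (ii) on $W$ with $\bb=0$. This suffices, since $h^i(\Oc_{W_s})$ is constant for general $s$.
\end{proof}

\begin{lem}\label{lem_semicont}
Let $M$ be a finitely generated $S$-module with a model over $A[x]_u$ that is flat over $A$, where $u(0)$ is a unit. Then
\[
\lambda\big(H^i_\mm(M)\big)\le\lambda\big(H^i_\mm(M_s)\big)\qquad\text{for all }s\in\Spec A.
\]
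If the left-hand side is finite, then equality holds for general $s$.
\end{lem}
\begin{proof}
By local duality we may replace $H^i_\mm(M)$ by $\Ext^{r-i}_S(M,S)$, and similarly on the fibers. Let $F$ be a resolution of the model by finite free modules. By flatness, its dual $F^*$ computes these Ext modules on all fibers.

Let $s$ be a non-generic point, and choose a discrete valuation ring $(V,\varpi)$ of $K$ dominating the local ring of $A$ at $s$. Put $E=H^{r-i}(F^*\otimes_AV)$. Then $E/\varpi E$ embeds in $H^{r-i}(F^*\otimes_AV/\varpi)$. For every $t$, the $V$-module $E/(x)^tE$ is finitely generated, so
\[
\dim_K\big(E/(x)^tE\big)\otimes_VK\le\dim_{V/\varpi}E/(\varpi,(x)^t)E\le\lambda\big(\Ext^{r-i}_{S_s}(M_s,S_s)\big).
\]
Letting $t\to\infty$ gives the inequality.

For the last statement, note that Ext commutes with taking general fibers, and that the general fibers of a module of finite length have the same length.
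\end{proof}

\section{Uniform bounds for local cohomology}\label{sect_bounds}
We keep the notation of Subsection \ref{subsect_models}. The characteristic of $K$ is arbitrary in this section.

\subsection{Sheaves with small fibers}
\begin{lem}\label{lem_smallfibers}
Let $\Ec$ be a coherent sheaf on $\PP^\ell_S$ whose support has dimension at most $\delta$, and let $a\ge0$. Assume that over each non-closed point of $\Spec S$, the fiber of the support is empty or has dimension less than $a$. Then there is $C$ such that for general $s$ and all $n\in\Z$,
\[
\lambda\big(H^a(\Ec_s(n))\big)\le C(1+|n|)^\delta.
\]
\end{lem}
\begin{proof}
We use induction on $\delta$. By a prime filtration we may assume that $\Ec=\Oc_Z$ with $Z$ integral. If $Z$ lies over $\mm$, then Lemma \ref{lem_poly}(i) applies. This covers the cases $\delta=0$ and $a=0$. So let the generic point of $Z$ lie over a prime $\qq\ne\mm$.

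\textsf{Step 1}: The fiber of $Z$ over $\qq$ has dimension less than $a$, and the field $\kappa(\qq)$ is infinite. Hence there are linear forms $g_1,\dots,g_a\in S[y_0,\dots,y_\ell]$ without common zero on that fiber. The image of $Z\cap V(g)$ in $\Spec S$ is closed and does not contain $\qq$. So some $f\in\mm\setminus\qq$ annihilates $\Oc_{Z\cap V(g)}$. Note that $f$ is a nonzerodivisor on $\Oc_Z$.

Choose $n_1\ge1$ such that, on a model of $Z$, the sheaves $\Oc(t)$ have no higher cohomology for $t\ge n_1$. The model is flat over a dense open subset of $\Spec A$, so the same vanishing holds on general fibers. The two properties of $f$ also hold on general fibers.

\textsf{Step 2}: We claim that $H^a(\Oc_{Z_s}(n))$ is annihilated by $f^w$, where
\[
N=|n|+n_1,\qquad w=a(a+1)N.
\]
Consider the Koszul complex $\Kc$ on $g_1^N,\dots,g_a^N$, with terms
\[
\Kc^j=\Oc_{Z_s}(n+jN)^{\oplus\binom aj},\qquad0\le j\le a.
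\]
Its cohomology sheaves are annihilated by the ideal sheaf generated by the $g_j^N$, hence by $f^{aN}$. At most $a+1$ of them are nonzero, so $f^w$ annihilates the hypercohomology of $\Kc$. The subcomplex $\Kc^{\ge1}$ consists of sheaves without higher cohomology and ends in degree $a$. Thus $\mathbb H^{a+1}(\Kc^{\ge1})=0$, and $\mathbb H^a(\Kc)\to H^a(\Kc^0)$ is surjective. The claim follows.

\textsf{Step 3}: By the claim, $H^a(\Oc_{Z_s}(n))$ embeds in $H^a\big((\Oc_{Z_s}/f^w)(n)\big)$. The sheaf $\Oc_{Z_s}/f^w$ has a filtration with $w$ quotients isomorphic to $\Oc_{Z_s}/f$. The induction hypothesis applies to $\Oc_Z/f$ with $\delta-1$, and gives the bound $w\cdot C(1+|n|)^{\delta-1}$. Since $w$ is linear in $|n|$, we are done.
\end{proof}

\subsection{Graded modules}
\begin{prop}\label{prop_bound}
Let $M=\bigoplus_nM_n$ be a finitely generated graded module over $S[y_0,\dots,y_\ell]$, where $\deg y_j=1$. Assume that the support of its sheaf $\widetilde M$ on $\PP^\ell_S$ has dimension at most $\delta$, and that $H^j_\mm(M_n)$ has finite length for $j\le i$ and $n\gg0$. Then there are $C$ and $n_0$ such that for general $s$ and all $n\ge n_0$,
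\[
\lambda\big(H^i_\mm((M_s)_n)\big)\le Cn^\delta.
\]
\end{prop}
\begin{proof}
Put $\Ec^b=\mathcal Ext^b(\widetilde M,\Oc(-\ell-1))$. Take a finite graded free resolution of $M$, and let $n_0\ge1$ exceed all its shifts. For general $s$, it specializes to a resolution of $M_s$, and the $\Ec^b_s$ are the corresponding sheaves for $M_s$. For $n\ge n_0$ we have $(M_s)_n=R\Gamma(\widetilde M_s(n))$. Duality on $\PP^\ell_{S_s}$ therefore gives a spectral sequence
\[
H^a(\Ec^b_s(-n))\Longrightarrow\Ext^{a+b-\ell}_{S_s}((M_s)_n,S_s).
\]
By local duality,
\[
\lambda\big(H^i_\mm((M_s)_n)\big)\le\sum_{a+b=r-i+\ell}\lambda\big(H^a(\Ec^b_s(-n))\big).
\]
The support of $\Ec^b$ lies in that of $\widetilde M$. It remains to check that each pair $(\Ec^b,a)$ in this sum satisfies the fiber condition of Lemma \ref{lem_smallfibers}.

Let $\xi$ be a point of the support of $\Ec^b$ lying over a prime $\qq\ne\mm$. Let $e$ be the dimension of its closure in $\PP^\ell_{\kappa(\qq)}$. By hypothesis and local duality, $\Ext^j_S(M_n,S)_\qq=0$ for $j\ge r-i$ and $n\gg0$. So $(M_n)_\qq$ has projective dimension at most $r-i-1$ for $n\gg0$. The stalk $\widetilde M_\xi$ is a filtered colimit of such modules, hence its flat dimension over $S_\qq$ is at most $r-i-1$.

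The ring $\Oc_{\PP^\ell_S,\xi}$ is flat over $S_\qq$, and its closed fiber is regular of dimension $\ell-e$. By change of rings, the projective dimension of $\widetilde M_\xi$ over it is at most $(r-i-1)+(\ell-e)$. Since $\Ec^b_\xi\ne0$, this number is at least $b$. We get $e\le a-1$, as required.
\end{proof}

\section{Lengths of local cohomology of powers}\label{sect_powers}
In this section $R$ is as in Theorem \ref{thm_main}, with $d\ge1$, and $I$ is a proper ideal generated by $\mu$ elements. It is convenient to work with $I^n$ instead of $R/I^n$. We assume that
\begin{equation}\label{eq_hyp}
H^j_\mm(I^n)\text{ has finite length for }j\le i\text{ and }n\gg0.
\end{equation}

We start with some reductions. After enlarging the ground field inside $R$, the residue field of $R$ is finite over it. After a finite extension of the ground field and a localization, the two fields coincide. This replaces $R$ by a flat local extension whose closed fiber is a field. It changes neither the hypotheses nor the lengths. For the same reason we may descend to a finitely generated subfield $K$. Thus we assume that
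\[
R=B_{(x)},\qquad B=K[x_1,\dots,x_r]/\mathfrak a,
\]
where $B$ is reduced and equidimensional of dimension $d$. Let $A$ be a finitely generated $\Z$-algebra with fraction field $K$.

Choose models $B_A$ and $I_A$. After inverting an element of $A$, the ring $B_A$ and the associated graded ring of $I_A$ are flat over $A$. Then $I_A^n$ and $B_A/I_A^n$ are flat for all $n$ at once, and the fiber of $I_A^n$ is the $n$th power $I_s^n$ of the ideal $I_s\subseteq R_s$.

\subsection{The Frobenius inequality}
\begin{prop}\label{prop_frob}
There are $C$ and $n_0$ with the following property. Let $s$ be a general closed point, of residue characteristic $p$. Then for all $n\ge n_0$ and all $N\ge p(n+\mu)$,
\[
\lambda\big(H^i_\mm(I_s^N)\big)\le p^d\,\lambda\big(H^i_\mm(I_s^n)\big)+C(N-pn+p)N^{d-1}.
\]
\end{prop}
\begin{proof}
Let $Q$ and $c$ be as in Lemma \ref{lem_disc}. For general closed $s$ we have an exact sequence
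\[
0\longrightarrow I_s^N\xrightarrow{\ c^p\ }I_s^{pn}\longrightarrow I_s^{pn}/c^pI_s^N\longrightarrow0.
\]
We bound the image and the kernel of the induced map $\psi\colon H^i_\mm(I_s^N)\to H^i_\mm(I_s^{pn})$.

\textsf{Step 1}: The module $Q_s^{1/p}$ is free of rank $p^d$ over $Q_s$. By Lemma \ref{lem_disc}, multiplication by $c$ factors into $R_s$-linear maps
\[
R_s^{1/p}\longrightarrow R_s^{\oplus p^d}\longrightarrow R_s^{1/p}.
\]
A monomial of degree $N\ge p(n+\mu)$ in $\mu$ elements is divisible by the $p$th power of a monomial of degree $n$. Hence $(I_s^N)^{1/p}\subseteq I_s^nR_s^{1/p}$, and the two maps restrict to
\[
(I_s^N)^{1/p}\subseteq I_s^nR_s^{1/p}\longrightarrow(I_s^n)^{\oplus p^d}\longrightarrow I_s^nR_s^{1/p}\subseteq(I_s^{pn})^{1/p}.
\]
The composite is the Frobenius pushforward of $c^p\colon I_s^N\to I_s^{pn}$. Pushforward commutes with local cohomology. It also preserves length, since $\kappa(s)$ is perfect. So the image of $\psi$ has length at most $p^d\lambda(H^i_\mm(I_s^n))$.

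\textsf{Step 2}: Consider the following graded modules over the Rees algebra of $I$:
\[
G=\bigoplus_tI^t/I^{t+1},\qquad G'=\bigoplus_tI^t/cI^t.
\]
Their sheaves are supported on Cartier divisors of the blowup of $I$, hence in dimension at most $d-1$. By \eqref{eq_hyp}, the modules $H^j_\mm(G_t)$ and $H^j_\mm(G'_t)$ have finite length for $j\le i-1$ and $t\gg0$. Proposition \ref{prop_bound} gives $C$ and $n_0$ such that, for general $s$ and all $t\ge n_0$, both
\[
H^{i-1}_\mm(I_s^t/I_s^{t+1})\quad\text{and}\quad H^{i-1}_\mm(I_s^t/cI_s^t)
\]
have length at most $Ct^{d-1}$.

The module $I_s^{pn}/c^pI_s^N$ has a filtration whose quotients are the $I_s^t/I_s^{t+1}$ with $pn\le t<N$, followed by $p$ copies of $I_s^N/cI_s^N$. Its $(i-1)$st local cohomology thus has length at most $C(N-pn+p)N^{d-1}$, and it surjects onto the kernel of $\psi$. Adding the two bounds finishes the proof.
\end{proof}

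\subsection{Asymptotes}
\begin{thm}\label{thm_ideal}
Assume \eqref{eq_hyp} and put $\Lambda(n)=\lambda(H^i_\mm(I^n))$. Then $\Lambda(n)/n^d$ has a finite limit $\gamma$. Moreover, $\Lambda(n)\ge\gamma n^d-C'n^{d-1}$ for a constant $C'$ and all $n\gg0$.
\end{thm}
\begin{proof}
Fix $n\ge n_0$ with $\Lambda(n)$ finite. For large $N$, let $p$ be the largest prime with $p(n+\mu)\le N$. By the prime number theorem, $p/N\to1/(n+\mu)$ as $N\to\infty$.

By Lemma \ref{lem_semicont}, there is a dense open subset of $\Spec A$ on which $\lambda(H^i_\mm(I_s^n))=\Lambda(n)$ and Proposition \ref{prop_frob} holds. It depends on $n$ but not on $N$. For $N\gg0$ it contains a closed point $s$ of residue characteristic $p$. Applying Lemma \ref{lem_semicont} to $I^N$, we obtain
\[
\Lambda(N)\le\lambda\big(H^i_\mm(I_s^N)\big)\le p^d\Lambda(n)+C(N-pn+p)N^{d-1}.
\]
Divide by $N^d$ and let $N\to\infty$. With $C'=C(\mu+1)$, this yields
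\[
\gamma:=\limsup_{N\to\infty}\frac{\Lambda(N)}{N^d}\le\frac{\Lambda(n)}{(n+\mu)^d}+\frac{C(\mu+1)}{n+\mu}\le\frac{\Lambda(n)}{n^d}+\frac{C'}n.
\]
So $\gamma$ is finite and the stated inequality holds. Since $C'$ does not depend on $n$, we also get $\gamma\le\liminf_n\Lambda(n)/n^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The case $d=0$ is trivial. Otherwise, use the long exact sequence of $0\to I^n\to R\to R/I^n\to0$. It shows that \eqref{eq_hyp} holds with $i+1$ in place of $i$. It also shows that the lengths of $H^i_\mm(R/I^n)$ and $H^{i+1}_\mm(I^n)$ differ by at most $\lambda(H^i_\mm(R))+\lambda(H^{i+1}_\mm(R))$. Now apply Theorem \ref{thm_ideal}.
\end{proof}

\subsection{Applications}
\begin{cor}\label{cor_lci}
Let $R$ be regular in Theorem \ref{thm_main}, and let $I\ne0$. Assume that $R/I$ is equidimensional and locally a complete intersection on the punctured spectrum. Then for every $i<\dim R/I$, the limit
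\[
\lim_{n\to\infty}\frac{\lambda\big(H^i_\mm(R/I^n)\big)}{n^d}=\lim_{n\to\infty}\frac{\lambda\big(\Ext_R^{d-i}(R/I^n,R)\big)}{n^d}
\]
exists and is finite. This applies in particular to the ideal of a smooth projective variety in characteristic zero.
\end{cor}
\begin{proof}
Each $R/I^n$ is equidimensional and Cohen--Macaulay on the punctured spectrum. Hence $H^j_\mm(R/I^n)$ has finite length for $j<\dim R/I$. Since $i\le d-2$, Theorem \ref{thm_main} applies. The two lengths agree by local duality.
\end{proof}

The mixed sums studied in \cite{NV} give many examples outside this class.

\begin{cor}
Let $R_1,R_2$ be polynomial rings over a field $k$ of characteristic zero, with nonzero proper homogeneous ideals $I_1,I_2$. For $l=1,2$, put $a_l=\min_{n\ge1}\depth R_l/I_l^n$. Assume that for all $n\ge1$, the local cohomology of $R_l/I_l^n$ has finite length in cohomological degrees less than $f_l$. Let $P=I_1+I_2\subseteq T=R_1\otimes_kR_2$. Then $\gamma_i(P)$ exists and is finite for every $i<\min\{f_1+a_2,\ a_1+f_2\}$.
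\end{cor}
\begin{proof}
By \cite[Lemma 2.2]{NV},
\[
P^n/P^{n+1}\cong\bigoplus_{t=0}^n(I_1^t/I_1^{t+1})\otimes_k(I_2^{n-t}/I_2^{n-t+1}).
\]
The local cohomology of $I_l^t/I_l^{t+1}$ vanishes in degrees less than $a_l$ and has finite length in degrees less than $f_l$. By the K\"unneth formula, that of $P^n/P^{n+1}$ has finite length in degrees at most $i$. The same then holds for $T/P^n$. If $i\le\dim T-2$, apply Theorem \ref{thm_main}. Otherwise $i>\dim T/P$ and the modules vanish.
\end{proof}

\section{Line bundles and graded components}\label{sect_bundles}

\subsection{Cohomology of line bundles}
\begin{proof}[Proof of Theorem \ref{thm_bundles}]
Let $X_j$ be the components of $X$. The cokernel of $\Oc_X\hookrightarrow\bigoplus\Oc_{X_j}$ is supported in dimension less than $d$. By Lemma \ref{lem_poly}(i), we may therefore assume that $X$ is integral. We may also assume that $X$ and $L$ are defined over a finitely generated field $K=\Frac A$, with $A$ finitely generated over $\Z$. Below, $C_1,C_2,\dots$ are constants independent of $n$, $s$ and $p$.

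\textsf{Step 1}: Let $B$ be a homogeneous coordinate ring of $X$, and $Q=K[z_0,\dots,z_d]$ a linear Noether normalization. Let $c$ be the form given by Lemma \ref{lem_disc}. Denote by $e$ its degree and by $\Delta\subset X$ its zero scheme.

Let $s$ be a general closed point, of residue characteristic $p$, and let $F$ be the absolute Frobenius of $X_s$. The rings $B_s^{1/p}$ and $Q_s^{1/p}$ are graded by $\frac1p\Z$. The part of $B_s^{1/p}$ in integer degrees has associated sheaf $F_*\Oc_{X_s}$. The corresponding part of $Q_s^{1/p}$ is free over $Q_s$, with basis the monomials
\[
z_0^{a_0/p}\cdots z_d^{a_d/p},\qquad0\le a_j<p,\quad p\mid\textstyle\sum a_j.
\]
There are $p^d$ of them, and their degrees lie in $[0,d]$. By Lemma \ref{lem_disc}, multiplication by $c$ factors as
\begin{equation}\label{eq_factor}
(F_*\Oc_{X_s})(-e)\longrightarrow\Vc\longrightarrow F_*\Oc_{X_s},
\end{equation}
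where $\Vc$ is a direct sum of $p^d$ line bundles $\Oc(-a)$ with $0\le a\le d$.

\textsf{Step 2}: Tensor \eqref{eq_factor} with $L^n$, where $n\ge1$, and take cohomology. By the projection formula, the composite becomes the first map of the exact sequence
\[
H^i(X_s,L^{pn}(-pe))\xrightarrow{\ c^p\ }H^i(X_s,L^{pn})\longrightarrow H^i(p\Delta_s,L^{pn}).
\]
Since $\kappa(s)$ is perfect, $F_*$ preserves dimensions. By Lemma \ref{lem_poly}(ii), the rank of the first map is thus at most
\[
h^i(X_s,\Vc\otimes L^n)\le p^d\big(h^i(X_s,L^n)+C_1n^{d-1}\big).
\]
By Lemma \ref{lem_poly}(i), the last term has dimension at most
\[
\sum_{j=0}^{p-1}h^i(\Delta_s,L^{pn}(-je))\le C_2\,p\,(pn)^{d-1}.
\]
With $C=C_1+C_2$, we conclude that
\begin{equation}\label{eq_frobbundle}
h^i(X_s,L^{pn})\le p^d\big(h^i(X_s,L^n)+Cn^{d-1}\big).
\end{equation}

\textsf{Step 3}: Fix $n$. For every large prime $p$ there is a closed point $s$ of residue characteristic $p$ at which the model is flat, \eqref{eq_frobbundle} holds, and $h^i(X_s,L^n)=h^i(X,L^n)$. By semicontinuity, $h^i(X,L^{pn})\le h^i(X_s,L^{pn})$. Hence \eqref{eq_frobbundle} holds on $X$ itself for all large primes $p$.

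Given a large $N$, let $p$ be the largest prime with $pn\le N$. Then $pn/N\to1$ as $N\to\infty$. By Lemma \ref{lem_poly}(ii),
\[
h^i(X,L^N)\le p^d\big(h^i(X,L^n)+Cn^{d-1}\big)+C_3(N-pn)N^{d-1}.
\]
It follows that
\[
\limsup_{N\to\infty}\frac{h^i(X,L^N)}{N^d}\le\frac{h^i(X,L^n)}{n^d}+\frac Cn.
\]
This holds for every $n\ge1$, which gives both assertions.
\end{proof}

\subsection{Density functions}
\begin{proof}[Proof of Theorem \ref{thm_density}]
Let $\sigma\colon Y\to\Proj R$ be the blowup of $\widetilde I$. The scheme $Y$ is reduced, of dimension at most $d-1$. Put $L=\widetilde I\cdot\Oc_Y$ and $H=\sigma^*\Oc(1)$, and let
\[
h(n,t)=h^i(Y,L^n\otimes H^t).
\]
For $n\gg0$ we have $R\sigma_*L^n=\widetilde{I^n}$. As $i\ge1$, this gives $\dim_kH^{i+1}_\mm(I^n)_t=h(n,t)$ for all $t$. The Matlis duals of $H^i_\mm(R)$ and $H^{i+1}_\mm(R)$ have dimension at most $i+1\le d-1$. So the long exact sequence yields
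\[
\big|\dim_kH^i_\mm(R/I^n)_t-h(n,t)\big|\le C(1+|t|)^{d-2}.
\]
It is therefore enough to study the functions $\phi_{i,n}(\tau)=h(n,\lfloor\tau n\rfloor)/n^{d-1}$.

Let $\tau=u/v$ be rational, with $v\ge1$. Theorem \ref{thm_bundles}, applied to $L^v\otimes H^u$, shows that $\phi_{i,n}(\tau)$ converges along multiples of $v$. (If $\dim Y<d-1$, it tends to zero by Lemma \ref{lem_poly}(i).) By Lemma \ref{lem_poly}(ii) it converges along all $n$. The same lemma shows that on each bounded interval,
\[
|\phi_{i,n}(\tau)-\phi_{i,n}(\tau')|\le C'\big(|\tau-\tau'|+1/n\big).
\]
Hence the $\phi_{i,n}$ converge uniformly on bounded intervals to a continuous function $\phi_i$.

The regularity of $R/I^n$ is bounded by a linear function of $n$ \cite{TW}. So there is $\beta$ such that $H^i_\mm(R/I^n)_t=0$ for $t>\beta n$, and $\phi_i$ vanishes for $\tau>\beta$. Summing over $-\alpha n\le t\le\beta n$ and dividing by $n^d$, we obtain the integral formula.
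\end{proof}

\begin{rem}
Suppose that $H^i_\mm(R/I^n)$ has finite length for $n\gg0$, but that some lower local cohomology does not. Then Theorem \ref{thm_main} does not apply. In the graded case, Theorem \ref{thm_density} still gives the limit of the full length if the initial degree of $H^i_\mm(R/I^n)$ has a linear lower bound. Without such a bound we do not settle the question.
\end{rem}

\section{Positive characteristic}\label{sect_charp}
In a fixed characteristic $p$, Frobenius only compares exponents whose ratio is close to a power of $p$. Between these scales the growth can oscillate. The example below lives on the flag threefold, whose irregular cohomology in positive characteristic was described by Griffith \cite{Gr}. The computation uses the colengths studied by Han and Monsky \cite{HM}.

\begin{ex}\label{ex_charp}
Let $k$ be a field of characteristic $p>0$. Let $X\subset\PP^2\times\PP^2$ be defined by $\omega=u_1v_1+u_2v_2+u_3v_3$, and let $R$ be its coordinate ring in the Segre embedding. It is a Cohen--Macaulay domain of dimension $4$. Let
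\[
I=(u_1v_1,u_1v_2,u_1v_3),\qquad\Lambda(n)=\lambda\big(H^1_\mm(R/I^n)\big).
\]
We will show that $\Lambda(n)$ is finite for all $n$, and that
\[
\liminf_{n\to\infty}\frac{\Lambda(n)}{n^4}=\frac1{64},\qquad\limsup_{n\to\infty}\frac{\Lambda(n)}{n^4}\ge\frac1{64}+\frac1{5000}.
\]

\textsf{Step 1}: The sheaf of $I^n$ is $\Oc_X(-n,0)$, so
\[
H^1_\mm(R/I^n)\cong H^2_\mm(I^n)\cong\bigoplus_tH^1(X,\Oc_X(t-n,t)).
\]
Line bundles on $\PP^2\times\PP^2$ have no $H^1$. Hence this module is the kernel of $\omega$ acting on
\[
W=\bigoplus_tH^2(\PP^2\times\PP^2,\Oc(t-n,t)).
\]
The space $W$ has a basis of monomials $u^{-\ba}v^{\bb}$ with $a_j\ge1$, $b_j\ge0$ and $|\ba|+|\bb|=n$. Group them according to $c_j=a_j+b_j$, and put $z_j=u_jv_j$. Then
\[
W\cong\bigoplus_{\mathbf c}k[z_1,z_2,z_3]/(z_1^{c_1},z_2^{c_2},z_3^{c_3}),
\]
where $\mathbf c$ runs over the triples of positive integers with sum $n$, and $\omega$ acts as $z_1+z_2+z_3$. Its kernel and cokernel have the same dimension, so
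\[
\Lambda(n)=\sum_{\mathbf c}\dim_kk[x,y]/(x^{c_1},y^{c_2},(x+y)^{c_3}).
\]

\textsf{Step 2}: The syzygies on $x^{c_1},y^{c_2},(x+y)^{c_3}$ form a free module of rank two. Its generators have degrees $m_1\le m_2$ with $m_1+m_2=n$. Put $\theta(\mathbf c)=m_2-m_1$. Computing the colength from the Hilbert series gives
\begin{equation}\label{eq_gap}
\Lambda(n)=\sum_{\mathbf c}\left(\frac{n^2+\theta(\mathbf c)^2}4-\frac{c_1^2+c_2^2+c_3^2}2\right).
\end{equation}
If a syzygy of degree $e\le n/2$ has entries without a common factor, then $m_1=e$. Indeed, if $m_1<e$, then $m_2>e$, and the syzygy would be a multiple of the first generator by a form of positive degree. We use this in two cases.
\begin{enumerate}[\quad\rm(a)]
\item If $\max c_j\ge n/2$, the Koszul syzygy on the other two forms gives $\theta(\mathbf c)=2\max c_j-n$.
\item If $q$ is a power of $p$ with $\max c_j\le q\le n/2$, the relation $x^q+y^q=(x+y)^q$ gives $\theta(\mathbf c)=n-2q$.
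\end{enumerate}

\textsf{Step 3}: Put $\theta_0(\mathbf c)=\max\{0,2\max c_j-n\}$, and let $\Lambda_0(n)$ be the sum \eqref{eq_gap} with $\theta_0$ in place of $\theta$. By (a), $\theta\ge\theta_0$, so $\Lambda\ge\Lambda_0$. The quotient $\Lambda_0(n)/n^4$ is a Riemann sum over the standard triangle. The mean of $c_1^2+c_2^2+c_3^2$ on that triangle is $1/2$, so only $\theta_0$ contributes to the limit:
\[
\lim_{n\to\infty}\frac{\Lambda_0(n)}{n^4}=\frac34\int_{1/2}^1(2t-1)^2(1-t)\,dt=\frac1{64}.
\]

Let $q\ge2$ be a power of $p$. For $n=2q$, (a) and (b) give $\theta=\theta_0$ for every triple. Hence $\Lambda(2q)=\Lambda_0(2q)$, which determines the lower limit.

For $n=2q+w$ with $w=\lfloor q/2\rfloor$, there are $\binom{q-w+2}2\ge q^2/8$ triples with $\max c_j\le q$. Each has $\theta_0=0$, and $\theta=w$ by (b). Thus $\Lambda(n)-\Lambda_0(n)\ge w^2q^2/32$. After division by $n^4$, the right-hand side tends to $1/5000$. This proves the bound for the upper limit.

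So Theorem \ref{thm_main} fails in characteristic $p$. Since $H^1_\mm(R/I^n)$ is concentrated in degrees $0\le t\le n$, Theorem \ref{thm_density} fails as well. The deduction of Theorem \ref{thm_density} from Theorem \ref{thm_bundles} does not use the characteristic. Consequently, there is a line bundle $L$ on $X$ for which $h^1(X,L^n)/n^3$ has no limit.
\end{ex}

\end{document}
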